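\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Simple torsion groups measure equivalent to a free group]{Simple torsion groups that are measure equivalent to a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

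\begin{document}
\begin{abstract}
We construct finitely generated, infinite, simple torsion groups that are measure equivalent to the free group of rank two. In particular, containing a non-abelian free subgroup is not an invariant of measure equivalence. The groups arise from a free group by killing high powers of elements, and the main point is a method to maintain an invariant random spanning tree of the Cayley graph throughout this process. As a consequence, we obtain non-amenable simple torsion groups that are exact, sofic and have the Haagerup property.
\end{abstract}
\maketitle

\section{Introduction}
Two countable groups are called \emph{measure equivalent} if they admit commuting, free, measure preserving actions on a non-zero $\sigma$-finite standard measure space, both with a fundamental domain of finite measure. This notion is due to Gromov, and one of the basic problems of the subject is to describe the groups that are measure equivalent to the free group $F_2$; see~\cite{Furman11,Gaboriau05}.

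A group is \emph{treeable} if the orbits of some free, probability measure preserving action are the components of a measurable forest. By a theorem of Hjorth~\cite{Hjorth06}, a finitely generated group is measure equivalent to $F_2$ exactly if it is treeable and non-amenable. There are two main sources of examples:
\begin{enumerate}
\item Virtually free groups and surface groups and, more generally, groups with a planar Cayley graph and elementarily free groups~\cite{BTW07,CGMT}.
\item Groups built from these and from amenable groups by free products, certain amalgams over amenable subgroups, and passage to subgroups~\cite{Gaboriau05}.
\end{enumerate}
To our knowledge, every non-amenable treeable group known so far contains $F_2$. Gaboriau and Lyons~\cite{GL09} showed that all non-amenable groups \emph{contain} a free group in a measurable sense. It is natural to ask whether a group without free subgroups can \emph{be} a free group in this sense.

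A necessary condition is that the first $\ell^2$-Betti number $b_1^{(2)}$ is positive~\cite{Gaboriau02}. Free Burnside groups of large odd exponent fail this test~\cite{DS26,FK23}. Other torsion groups pass it: L\"uck and Osin~\cite{LO11} found residually finite examples, Osin and Thom~\cite{OT13} simple ones, and Kionke and Schesler~\cite{KS24} hereditarily just-infinite ones. These results say that a torsion group with hardly any quotients can share one numerical invariant with free groups. This is far from sufficient for treeability, as $(F_2\times F_2)*\Z$ shows. Here we prove that such a group can share all measure equivalence invariants with $F_2$.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $d\geq 2$ and $0<\varepsilon<1$. There is a $d$-generated, infinite, simple torsion group $G$ that is measure equivalent to $F_2$. More precisely, the Cayley graph of $G$ carries a $G$-invariant random spanning tree, and $b_1^{(2)}(G)>d-1-\varepsilon$.
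\end{theorem*}

Thus the measure equivalence class of $F_2$ contains counterexamples to the von Neumann--Day problem and to the general Burnside problem. These groups inherit the Haagerup property, weak amenability and exactness from $F_2$, and all of their non-amenable subgroups have positive first $\ell^2$-Betti number (Corollary~\ref{cor:properties}). The method also gives $p$-groups for odd $p$. It does not give residually finite examples; see Problem~\ref{prob:rf}.

As in~\cite{LO11,OT13}, the group is obtained by successively imposing relations $w_j^{N_j}=1$ with rapidly growing exponents, and simplicity is enforced by the device of coprime exponents from~\cite{OT13}. What is new is the tree. A spanning tree has to omit one edge for each $2$-cell of the Cayley complex. As for minimal spanning forests~\cite{LPS06}, we assign a random number to every edge and delete the smallest edge of each cell. This yields a tree if different cells lose different edges, as in the staggered presentations of combinatorial group theory~\cite{LS77}, and if the resulting rerouting of edges terminates. For planar groups a selection of this kind is provided by one-ended spanning forests of the dual graph~\cite{CGMT}. In our situation there is no dual graph, since every edge lies on infinitely many cells.

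We obtain the random numbers as the pointwise minimum of a Poisson family of sparse functions, in the manner of the max-stable processes of Brown and Resnick~\cite{BR77}. The intensity of this family is an infinite, scale covariant measure which we call a \emph{current}. The key step, Theorem~\ref{thm:key}, carries a current from a hyperbolic group $P$ to $P/\ncl{w^N}$ without changing it on a given ball. It glues copies of the old functions along the axes of $w$ in a tree-like pattern. As the group is going to be a torsion group, the glued functions must not follow any periodic direction for long. We arrange this with the Lov\'asz local lemma, an idea which goes back to the non-repetitive colourings of~\cite{AGHR02}.

\section{Staggered functions and spanning trees}
We fix a free group $F$ with a basis $S$ of cardinality $d\geq2$. The Cayley graph $\Gamma$ of a quotient $P$ of $F$ has one edge from $x$ to $xs$ for each $x\in P$ and $s\in S$, so that $P$ acts freely on the edge set $E$. We write $\dist$ for the word metric. In metric statements an edge is represented by its initial vertex.

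A presentation $P=\langle S\mid w_i^{N_i},\ i\in I\rangle$ is called \emph{regular} if $w_i$ has order $N_i$ in $P$ and the loops with label $w_i^{N_i}$ are simple. Each coset $x\langle w_i\rangle$ then determines such a loop, which we call a \emph{cell of type $i$}. Attaching one disc along each cell, we obtain a simply connected complex $X$. All presentations in this section are regular.

\begin{definition}
The \emph{support} of a function $y\colon E\to(0,\infty]$ is the set of edges on which it is finite. We say that $y$ is \emph{staggered} if
\begin{enumerate}
\item on every cell that contains an edge of $\supp y$, the minimum of $y$ is attained at exactly one edge, the \emph{leading edge} of the cell, and
\item different cells have different leading edges.
\end{enumerate}
An edge of $\supp y$ that is not leading for any cell is called \emph{spare}.
\end{definition}

We write $e\to f$ if $e$ is the leading edge of a cell that contains the edge $f\neq e$. In this case $y(e)<y(f)$. Let $R(e)$ be the set of edges that can be reached from $e$ by following zero or more arrows.

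\begin{lemma}\label{lem:tree}
Let $Y\colon E\to(0,\infty)$ be staggered. Then $X$ is contractible and the spare edges form a forest. If all sets $R(e)$ are finite, this forest is a spanning tree.
\end{lemma}
\begin{proof}
Consider a non-trivial integral combination of cells. Among the cells occurring in it, choose one with the smallest minimum, and let $e$ be its leading edge. No other cell of the combination contains $e$, since $e$ would be leading for that cell as well. So $e$ occurs in the boundary of the combination. It follows that $H_2(X)=0$, hence $X$ is contractible, and that every non-zero cycle of $\Gamma$ contains a leading edge.

The endpoints of a leading edge $e$ are joined by the edges $f$ with $e\to f$, and $R(f)\subsetneq R(e)$ for each of them. By induction on $|R(e)|$ they are joined by spare edges.
\end{proof}

\begin{lemma}\label{lem:cyclic}
Assume that $P$ is infinite, that $X$ is contractible and that all $N_i$ are odd. Then $P$ has no non-trivial finite normal subgroup, and its infinite virtually cyclic subgroups are cyclic.
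\end{lemma}
\begin{proof}
Let $g$ have prime order $p$. By Smith theory the fixed point set of $g$ in $X$ is $\F_p$-acyclic. It consists of centres of cells, so it is a single point. Hence the centralizer of $g$ lies in a cyclic group of order $N_i$. Therefore $P$ has no involutions, and no infinite subgroup of $P$ has a non-trivial finite normal subgroup. Both assertions follow.
\end{proof}

\begin{definition}
A \emph{profile} is a staggered function with non-empty support such that the quotient of any two finite values is a power of $2$. A \emph{current} is a $P$-invariant Borel measure $\mu$ on the space of profiles with the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} We have $\mu(t\mathcal A)=t\mu(\mathcal A)$ for all $t>0$ and all Borel sets $\mathcal A$, and $\mu\{y(e)\leq1\}=1$ for all $e\in E$.
\item\label{C2} The numbers $q(r)=\sup_{\dist(e,f)\geq r}\mu\{y(e)\leq 1,\ y(f)<\infty\}$ tend to $0$ as $r\to\infty$.
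\end{enumerate}
We write $Y_\mu$ for the pointwise minimum of the points of a Poisson process with intensity $\mu$.
\end{definition}

By \ref{C1}, the finite values of the Poisson points at a given edge form a standard Poisson process on $(0,\infty)$. So $Y_\mu$ is a well-defined, invariant random function from $E$ to $(0,\infty)$.

\begin{proposition}\label{prop:poisson}
Let $I$ be finite and let $\mu$ be a current. Almost surely, $Y=Y_\mu$ is staggered and all sets $R(e)$ are finite.
\end{proposition}
\begin{proof}
Almost surely, different Poisson points have no finite value in common. The minimum of $Y$ on a cell is therefore attained by a single point $y$, and only at the leading edge for $y$. If $e$ is leading for two cells, then the same holds for the point $y$ with $y(e)=Y(e)$, which is impossible. Thus $Y$ is staggered.

Call two edges adjacent if they lie on a common cell. In this proof, paths and distances refer to the resulting graph on $E$, whose degrees are less than some $\Delta$. By K\"onig's lemma it suffices to exclude an infinite chain $e_0\to e_1\to\cdots$ with a given first edge $e_0$.

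Let $J_k=[2^k,2^{k+1})$. Different values of $Y$ in $J_k$ come from different Poisson points. By the Mecke formula, the probability that $Y$ is strictly increasing with values in $J_k$ along $n$ given edges is thus at most $2^{kn}/n!$. In particular, almost surely every chain has only finitely many values in each $J_k$. So the number $n_k$ of its edges with $Y<2^k$ is finite.

Put $A=6\Delta^2$. If $n\geq A2^k$, then the probability that there is such an increasing path with $n$ edges, starting within distance $n$ of $e_0$, is at most $\Delta^{2n}2^{kn}/n!\leq 2^{-n}$. These bounds are summable over $k\geq0$ and $n\geq A2^k$. Hence, almost surely, every chain satisfies
\[
n_{k+1}\leq n_k+\max\{n_k,\ A2^k\}
\]
for large $k$. Consequently there is an integer $L$, depending on the chain, with $n_k\leq L2^k$ for all $k\geq 0$.

Now fix $L$ and an integer $b>L\log\Delta$. Choose $r\geq1$ with $4b\,q(r)\leq1$, and then $s$ such that any $s$ edges include $2b$ edges whose pairwise distances in $\Gamma$ are at least $r$. By inclusion and exclusion, any set $Q$ of $s$ edges satisfies
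\[
\mu\{\min\nolimits_Q y\leq t\}\geq (2b-4b^2q(r))\,t\geq bt .
\]
So the probability that $Y\geq2^k$ on some path of $s$ distinct edges starting within distance $L2^k$ of $e_0$ is at most $\Delta^{L2^k+s}\exp(-b2^k)$. This is summable in $k$. An infinite chain with $n_k\leq L2^k$ contains such a path for every $k$. Hence there is almost surely no such chain, for any $L$.
\end{proof}

\section{A result on high powers in hyperbolic groups}\label{sec:hyp}
A word over $S^{\pm1}$ is \emph{minimal in $P$} if it represents an element of infinite order and no conjugate of this element is represented by a shorter word. A \emph{$v$-path} is a bi-infinite path with label $\cdots vvv\cdots$.

Let $P$ be a non-elementary hyperbolic quotient of $F$. The $v$-paths of all minimal words $v$ are quasi-geodesics with common constants. Indeed, they are $|v|$-local geodesics, so this follows from~\cite[III.H.1.13]{BH99} for all but finitely many $v$.

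Let $w$ be a minimal word such that $\langle w\rangle$ is a maximal virtually cyclic subgroup of $P$. Every coset $x\langle w\rangle$ lies on a $w$-path $\ell$, which we call a \emph{line}. The elements of the coset are the \emph{positions} of $\ell$. Distances between positions are counted in periods, so $xw^i$ and $xw^k$ are $|i-k|$ apart. Let $\pi_\ell(x)$ be the first among the positions of $\ell$ that are closest to $x$, and put
\[
d_\ell(x,x')=|\pi_\ell(x)-\pi_\ell(x')|,\qquad D(x,x')=\sup_\ell d_\ell(x,x').
\]
Then $D$ is a $P$-invariant pseudo-metric. In this section the constants in $O(1)$ depend only on $P$ and $w$, and $\approx$ means that the distance is $O(1)$. We use the following standard facts, in which $c_0=O(1)$; see~\cite{BBF15,BH99,Coulon14}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $D(x,x')\leq O(1)\dist(x,x')$, and $\dist(1,w^r)=\tau|r|+O(1)$ for some $\tau>0$.
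\item\label{P2} Let $\gamma$ be a geodesic from $x$ to $x'$. Up to $O(1)$, it projects between $\pi_\ell(x)$ and $\pi_\ell(x')$. If $\gamma$ stays at distance more than $c_0$ from $\ell$, then $d_\ell(x,x')\leq c_0$. If $d_\ell(x,x')>c_0$, then $\gamma$ consists of three parts. The middle part runs $O(1)$-close to $\ell$ from $\pi_\ell(x)$ to $\pi_\ell(x')$, and the outer parts project $O(1)$-close to $\pi_\ell(x)$ and $\pi_\ell(x')$, respectively.
\item\label{P3} If $\ell\neq\ell'$, then $\pi_\ell(\ell')$ has diameter $O(1)$.
\item\label{P4} If $\ell\neq\ell'$ and $\pi_\ell(x)$ is more than $c_0$ away from $\pi_\ell(\ell')$, then $\pi_{\ell'}(x)\approx\pi_{\ell'}(\ell)$.
\item\label{P5} If $g\in P$ moves both endpoints of a geodesic by at most $M$, then it moves all of its vertices by at most $M+O(1)$.
\end{enumerate}

\begin{proposition}\label{prop:powers}
Let $K=\ncl{w^N}$, and let $P'=P/K$ have Cayley graph $\Gamma'$. The following hold if $N$ is sufficiently large.
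\begin{enumerate}[label=(\alph*)]
\item\label{it:green} $P'$ is non-elementary hyperbolic, and $D(x,kx)\geq0.9N$ for all $x\in P$ and $k\in K\setminus\{1\}$.
\item\label{it:geod} If a path from $x$ to $x'$ maps to a geodesic of $\Gamma'$, then $D(x,x')\leq0.51N$.
\item\label{it:per} If $v$ is minimal in $P'$, then any two vertices $x,x'$ of a $v$-path in $\Gamma$ satisfy $D(x,x')\leq0.55N$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part \ref{it:green} is small cancellation theory over hyperbolic groups, due to Olshanskii~\cite{Olshanskii93}; see also~\cite{Delzant96}. The inequality is Greendlinger's lemma~\cite[Lemmas 4.1 and 6.6]{Olshanskii93}. It says that, for any $\eta>0$ and large $N$, a geodesic from $x$ to $kx$ passes $O(1)$-close to two positions of some line that are at least $(1-\eta)N$ apart.

\ref{it:geod} Suppose that $r=d_\ell(x,x')>N/2$. By \ref{P1} and \ref{P2},
\[
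\dist(x,x')=\dist(x,\pi_\ell(x))+\tau r+\dist(x',\pi_\ell(x'))+O(1).
\]
Let $k\in K$ be the element that shifts $\ell$ by $N$ positions and moves $\pi_\ell(x')$ in the direction of $\pi_\ell(x)$. The same expression with $|r-N|$ in place of $r$ is an upper bound for $\dist(x,kx')$. Since $\dist(x,x')\leq\dist(x,kx')$, we get $r\leq N/2+O(1)$.

\ref{it:per} The word $v$ is minimal in $P$ as well. Suppose that $d_\ell(x,x')>0.55N$. Since $v$-paths are uniform quasi-geodesics, there is a subpath $\alpha$ from $p$ to $p'$ that is $O(1)$-close to $\ell$ and satisfies $d_\ell(p,p')\geq0.55N-O(1)$. Subpaths of length at most $|v|$ map to geodesics in $\Gamma'$. By \ref{it:geod}, $\alpha$ is therefore longer than $|v|$.

Let $g$ be the conjugate of $v^{\pm1}$ that shifts the $v$-path by $|v|$ steps in the direction of $\alpha$. Then $d_\ell(p,gp)\leq0.51N$, so $d_\ell(gp,p')\geq0.04N-O(1)$. Both $gp$ and $p'$ lie on $g\alpha$, so they are $O(1)$-close to $g\ell$. Now \ref{P3} forces $g\ell=\ell$. Hence $v$ is conjugate to a power of $w$ and has finite order in $P'$, a contradiction.
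\end{proof}

\section{Currents, aperiodic labellings and gluing}
In this section we show how a current survives a new relation. Two further properties have to be carried along. The first says that the profiles do not follow a periodic direction for long. The second says that they can provide a leading edge for any future relator.

\subsection{Admissible currents}
The endpoints of the edges in $\supp y$ are called the \emph{vertices of $y$}.

\begin{definition}
Let $P$ be given by a finite regular presentation and let $\mu$ be a current. The pair $(P,\mu)$ is \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $P$ is non-elementary hyperbolic, and the $v$-paths of minimal words $v$ are simple.
\item\label{A2} For every $M$ there is $B(M)$ such that almost every profile $y$ has the following property. If $p$ and $p'$ lie on a geodesic between two vertices of $y$, and some element of infinite order moves both by at most $M$, then $\dist(p,p')\leq B(M)$.
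\item\label{A3} Let $c$ be the $v$-path of a minimal word $v$. On a set of profiles of positive measure, the minimum over $c$ is attained at exactly one edge, and this edge is spare.
\end{enumerate}
\end{definition}

For the free group with no relators, let $\mu_0$ be the measure on functions supported on a single edge that is given by counting measure on $E$ times Lebesgue measure on the value. Clearly $(F,\mu_0)$ is admissible.

\subsection{Parenthesis: Aperiodic labellings}
Let $P$ and $w$ be as in Section~\ref{sec:hyp}. A \emph{$W$-labelling} consists of a partition of the positions of every line into \emph{windows} of $W$ consecutive positions, and a map $\varphi\colon P\to\Z/W\Z$ that is bijective on every window.

\begin{lemma}\label{lem:label}
Let $C,W,N\in\N$ with $W\geq32(2C+1)^2$. There are numbers $b(h)\in\N$, $h\in P$, and a $P$-invariant random $W$-labelling with the following property. If $h\notin\langle w\rangle$ has infinite order, $x\in P$ and $3W\leq|r|\leq N$, then there is $1\leq k\leq b(h)$ such that
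\[
\varphi(xh^kw^i)\neq\varphi(xh^kw^{r+i'})\qquad\text{for all } |i|,|i'|\leq C .
\]
\end{lemma}
\begin{proof}
We use the local lemma in the following form. Consider countably many independent random variables with finite ranges, and a family of bad events. Assume that each event involves boundedly many variables and each variable is involved in boundedly many events. Assume further that there are $\xi(A)\in(0,1)$ with $\mathbb P(A)\leq\xi(A)\prod_{A'}(1-\xi(A'))$, where $A'$ runs over the events that share a variable with $A$. In each round, resample a maximal family of occurring events with disjoint sets of variables, selected greedily according to independent uniform marks. Then almost surely every variable changes only finitely often, and the limit avoids all bad events. This is the theorem of Moser and Tardos~\cite{MT10}; see~\cite{Bernshteyn19,Kun13} for the countable case.

Choose the partitions uniformly and independently for all lines, and condition on them. Label the positions of each window by $u,u+1,\dots,u+W-1$, with independent uniform variables $u\in\Z/W\Z$. Let $A(h,x,r)$ be the event that the assertion fails for $h,x,r$.

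The cosets $xh^k\langle w\rangle$ are pairwise distinct, because $\langle w\rangle$ is maximal virtually cyclic. Two labels in different windows agree with probability $1/W$. Hence $A(h,x,r)$ has probability at most $32^{-b(h)}$. It involves at most $4b(h)$ windows, and for fixed $h$ each window is involved in at most $8b(h)WN$ of these events. Choose the numbers $b(h)$ so large that $\sum_h8b(h)WN2^{-b(h)}\leq1/2$, and put $\xi(A(h,x,r))=2^{-b(h)}$. Then
\[
\xi(A)\prod\nolimits_{A'}(1-\xi(A'))\geq2^{-b(h)}2^{-4b(h)}=32^{-b(h)} .
\]
The resampling procedure is equivariant. So for every finite set of elements $h$ we obtain an invariant random labelling that avoids the corresponding events. The space of labellings is compact and the constraints are closed, so a weak limit avoids all of them.
\end{proof}

\subsection{The key step: Construction of currents}

\begin{theorem}\label{thm:key}
Let $(P,\mu)$ be admissible. Let $w$ be a minimal word such that $\langle w\rangle$ is a maximal virtually cyclic subgroup, and let $\rho>0$. For every sufficiently large $N$, the presentation of $P'=P/\ncl{w^N}$ obtained by adding the relator $w^N$ is regular, and there is a current $\mu'$ such that
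\begin{enumerate}[label=(\alph*)]
\item $(P',\mu')$ is admissible,
\item\label{it:local} the balls of radius $\rho$ around $1$ in $\Gamma$ and $\Gamma'$ are identified by the quotient map, and $Y_\mu$ and $Y_{\mu'}$ have the same distribution on them.
\end{enumerate}
\end{theorem}
\begin{proof}
We first work in $\Gamma$ and treat the lines as additional, infinite cells. From now on the constants in $O(1)$ may depend on $P$, $w$ and $\mu$, but on nothing else. We choose parameters $m$, $C$, $W$, $N$ in this order, each sufficiently large, where $C=O(1)$ is specified in Step~6.

\smallskip
\emph{Step 1: Crossings.}
A conjugate of $w$ moves the points that are $O(1)$-close to its line by $O(1)$. Hence \ref{A2} and \ref{P2} show that
\begin{equation}\label{eq:bounded}
D(x,x')=O(1)\qquad\text{for all vertices $x,x'$ of a profile.}
\end{equation}
A \emph{crossing} of a profile $y$ is a line $\ell$ that contains an edge of $\supp y$. Its \emph{anchor} is the last position of $\ell$ that precedes all these edges, and its \emph{value} is the minimum of $y$ on $\ell$. By \eqref{eq:bounded}, these edges and the projections to $\ell$ of all vertices of $y$ are $O(1)$-close to the anchor.

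We mark $y$ at random. Independently of the others, each spare edge that lies on a line picks one of the lines through it uniformly, and \emph{offers} itself to this line with probability $\theta$. A crossing $\ell$ is \emph{special} if its value is attained at only one edge of $\ell$ and this edge is offered to $\ell$. Otherwise it is \emph{ordinary}.

Let $\nu$ be the marked version of $\mu$, restricted to the profiles for which the line of $\langle w\rangle$ is a crossing with anchor $1$. By \ref{C1}, the value of this crossing is distributed according to $\kappa\,dt$ for some $0<\kappa<\infty$. The special crossings contribute $\theta\sigma_0\,dt$, where $\sigma_0>0$ by \ref{A3}. We fix $m\geq2$ and $\theta<1$ such that $\sigma:=\theta\sigma_0$ equals $2\kappa/(m+2)$, that is,
\begin{equation}\label{eq:balance}
m\sigma/2=\kappa-\sigma .
\end{equation}
By scale covariance, there are probability measures $\nu_s$ and $\nu_o$ on special and ordinary crossings with anchor $1$ and value $1$ such that $\nu$ is the image of $(\sigma\nu_s+(\kappa-\sigma)\nu_o)\otimes dt$ under $(y,t)\mapsto ty$.

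\smallskip
\emph{Step 2: Gluing.}
We sample a labelling from Lemma~\ref{lem:label} and keep it fixed. Put $a=\lceil0.3N/W\rceil$ and $J=\{0,a+4,a+8,\dots,a+4m\}$. A \emph{frame} is a tuple $(z_0,\dots,z_m)$ of positions of one line, all with the same label, whose windows form a translate of $J$ or $-J$, in any order. The entry that corresponds to $0\in J$ is called \emph{isolated}. Any two entries are between $3W$ and $0.31N$ apart, and the isolated entry is at least $0.3N$ away from the others. For each $i$, every position is the $i$-th entry of exactly $2(m+1)!$ frames.

A \emph{node} consists of a frame and $m+1$ marked profiles
\[
z_0\cdot\tfrac t2y_0,\quad z_1\cdot ty_1,\quad\dots,\quad z_m\cdot ty_m ,
\]
where the dot denotes translation. We give each frame the weight $1/(2(m+1)!)$, and distribute $(t,y_0,\dots,y_m)$ according to $\frac\sigma2dt\otimes\nu_s\otimes\nu_o^{\otimes m}$. Consider the induced measure on nodes with one distinguished member, and forget everything except this member and the line. The member at $z_0$ yields special crossings, with values distributed as $\sigma\,dt$. The other members yield ordinary crossings, with values distributed as $(m\sigma/2)\,dt$. By \eqref{eq:balance} we obtain exactly the measure on pairs (marked profile, crossing) that is induced by $\mu$.

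We can therefore disintegrate, and \emph{attach a random node} to a given crossing of a given marked profile. Explicitly, the frame is uniform among those that have the anchor as entry $z_0$ if the crossing is special, and as one of $z_1,\dots,z_m$ if it is ordinary. The remaining members are independent, with the appropriate scaling. We note that
\begin{equation}\label{eq:escape}
\begin{gathered}
\text{with probability $1/(2m+2)$ the given anchor is isolated}\\
\text{and all other entries lie on a prescribed side of it.}
\end{gathered}
\end{equation}

Start with a marked profile, or with a node. Attach independent random nodes to all crossings that do not have one yet, and repeat this for the new profiles. The result is a \emph{configuration}: a bipartite tree whose vertices are nodes and marked profiles. We call these profiles the \emph{pieces}.

\smallskip
\emph{Step 3: The geometry of a configuration.}
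Let $x$ and $x'$ be vertices of two pieces. Let $\ell_1,\dots,\ell_n$ be the lines of the nodes on the path between these pieces in the tree. Suppose that this path enters the $i$-th node at the position $z_i$ and leaves it at $z_i'$. We claim that
\begin{equation}\label{eq:chain}
\pi_{\ell_i}(x)\approx z_i,\qquad\pi_{\ell_i}(x')\approx z_i',\qquad d_\ell(x,x')=O(1)\ \text{ for all other lines }\ell .
\end{equation}
The first assertion holds for $i=1$ by Step~1. The lines $\ell_i$ and $\ell_{i+1}$ are different crossings of one piece, so $\pi_{\ell_i}(\ell_{i+1})\approx z_i'$ and $\pi_{\ell_{i+1}}(\ell_i)\approx z_{i+1}$ by \ref{P3}. If $\pi_{\ell_i}(x)\approx z_i$, then \ref{P4} applies, since $|z_i-z_i'|\geq3W$. It gives $\pi_{\ell_{i+1}}(x)\approx z_{i+1}$, with a constant that does not depend on the previous one. The second assertion is symmetric.

Let $\ell$ be another line. For each $i$, the set $\pi_{\ell_i}(\ell)$ is far from $\pi_{\ell_i}(x)$ or from $\pi_{\ell_i}(x')$. By \ref{P4}, $\pi_\ell(\ell_i)$ is $O(1)$-close to $\pi_\ell(x)$ or to $\pi_\ell(x')$. So in the sequence $x,\ell_1,\dots,\ell_n,x'$ there are two consecutive terms, of which the first projects near $\pi_\ell(x)$ and the second near $\pi_\ell(x')$. They meet a common piece, and \eqref{eq:bounded} completes the proof of \eqref{eq:chain}.

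We record three consequences.
\begin{enumerate}[label=(\roman*)]
\item\label{it:small} $D(x,x')\leq0.32N$.
\item\label{it:far} By \ref{P1} and the choice of $W$, different pieces have distance more than $2\rho+2$, and no cell of $P$ meets two of them.
\item\label{it:one} A line that contains edges of two pieces is the line of a node to which both belong. Indeed, by \ref{P3} and \eqref{eq:chain} it equals every $\ell_i$, so $n=1$. In particular, each line carries at most one node.
\end{enumerate}

Let $\tilde y$ be the pointwise minimum of all pieces. Quotients of its finite values are powers of $2$. By \ref{it:far}, every cell that meets $\supp\tilde y$ keeps the leading edge it has in its piece. By \ref{it:one}, on every line that meets $\supp\tilde y$ the minimum is attained only at the offered edge of the special crossing. This edge is spare in its piece and is offered to only one line. Hence $\tilde y$ is \emph{staggered with respect to the cells and the lines together}.

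\smallskip
\emph{Step 4: The measure.}
Growing a configuration from a $\mu$-distributed marked profile, or from a node, defines a measure on configurations with a distinguished vertex of the tree. By Step~2, the two ways of starting induce the same measure on configurations with a distinguished piece and an adjacent node. So our measure is invariant under moving the distinguished vertex along an edge of the tree. It is therefore invariant under the countable Borel equivalence relation of having the same underlying configuration.

This relation is smooth. Hence the measure is obtained from a unique measure on configurations by counting the vertices. We average over the labelling and call the result $\tilde\mu$. It satisfies
\begin{equation}\label{eq:palm}
\int\sum_{y\text{ piece of }\omega}\Phi(\omega,y)\,d\tilde\mu(\omega)=\int\mathbb E\,\Phi(\omega_y,y)\,d\mu(y)
\end{equation}
for all Borel functions $\Phi\geq0$. Here $\omega_y$ is grown from $y$, and the expectation includes the labelling and the marks. The formula shows that $\tilde\mu$ is $P$-invariant and that the functions $\tilde y$ satisfy \ref{C1}.

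\smallskip
\emph{Step 5: The functions $\tilde y$ satisfy \ref{C2}.}
Let $\dist(e,f)\geq r$. By \eqref{eq:palm} we have to bound the probability that a configuration grown from a random profile with $y(e)\leq1$ contains $f$. Let $\mathcal L$ be the finite set of lines with $d_\ell(e,f)\geq W$, and let $n=|\mathcal L|$. If $f$ is reached, then by \eqref{eq:chain} the path to its piece uses exactly the lines in $\mathcal L$. By \ref{it:one}, each piece on this path is crossed by at most one line of $\mathcal L$ that has not been used before. So we can reveal the path step by step.

At each node, some entry has to be close to $\pi_\ell(f)$, hence on a prescribed side of the entry at which we arrive. By \eqref{eq:escape}, the probability of reaching $f$ is at most $(1-\frac1{2m+2})^n$.

On the other hand, one of the $n+1$ pieces has to contain an edge at distance at least $r'=r/(n+1)-O(N)$ from the point where this piece is entered. This edge is $O(1)$-close to $f$ or to one of the points $\pi_\ell(e)$ with $\ell\in\mathcal L$. Given the past, every piece after the first is a rescaled translate of a sample of $\nu_s$ or $\nu_o$. The probability is therefore also at most $c_1(n+1)^2q(r'-O(1))$, with $c_1$ independent of $n$ and $r$. The smaller of the two bounds tends to $0$ as $r\to\infty$, uniformly in $n$.

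\smallskip
\emph{Step 6: The functions $\tilde y$ satisfy \ref{A2}.}
In this step, `bounded' means bounded in terms of $M$ and the parameters, independently of the configuration. Let $\gamma$ be a geodesic between vertices $x$ and $x'$ of $\tilde y$. Let $g$ have infinite order and move $p,p'\in\gamma$ by at most $M$, where $p$ precedes $p'$. We assume that $\dist(p,p')$ is large and derive a contradiction.

By \eqref{eq:chain} and \ref{P2}, $\gamma$ is covered by segments of two kinds. Some run along a line $\ell_i$ from $z_i$ to $z_i'$ and have length $O(N)$. The others are $O(1)$-close to a geodesic between two vertices of one piece. By \ref{P5} and \ref{A2} for $\mu$, a segment of the second kind meets $[p,p']$ in a set of bounded length. So there is a segment of the first kind at bounded distance from the midpoint of $[p,p']$.

Let it run along $\ell$ from $z$ to $z'=zw^r$, so that $3W\leq|r|\leq N$. By \ref{P5}, the element $h=z^{-1}gz$ has length at most $M+O(1)$. Thus there are only finitely many possibilities for $h$.

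Suppose that $h\in\langle w\rangle$. The centralizer of $h$ is $\langle w\rangle$, so the points that $g$ moves by at most $M$ are at bounded distance from $\ell$. Since $d_\ell(p,p')\leq0.32N+O(1)$, the distance $\dist(p,p')$ is bounded, a contradiction.

Hence $h\notin\langle w\rangle$. Let $1\leq k\leq b(h)$; note that $b(h)$ is bounded. The points $p$ and $p'$ are far from $\ell$ and project $O(1)$-close to $z$ and $z'$. They are moved by at most $b(h)M$ under $g^{-k}$. By \ref{P2}, the points $g^{-k}p$ and $g^{-k}p'$ are also far from $\ell$ and project $O(1)$-close to $z$ and $z'$. They therefore lie on the two outer parts of the geodesic $g^{-k}\gamma$, and \ref{P2} gives
\[
\pi_{g^k\ell}(x)\approx g^kz=zh^k,\qquad\pi_{g^k\ell}(x')\approx g^kz'=zh^kw^r .
\]
By \eqref{eq:chain}, the line $g^k\ell$ is one of the $\ell_i$, with $z_i\approx zh^k$ and $z_i'\approx zh^kw^r$. The constant implied here does not depend on $M$, $W$ or $N$, and we take it as $C$. The positions $z_i$ and $z_i'$ belong to one frame, so they have the same label. As this holds for all $k\leq b(h)$, we contradict Lemma~\ref{lem:label}.

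\smallskip
\emph{Step 7: The functions $\tilde y$ satisfy \ref{A3} for words that are minimal in $P'$.}
Let $v$ be such a word and let $c$ be a $v$-path in $\Gamma$. As $v$ is minimal in $P$, there is a set of profiles $y$ of positive measure whose minimum on $c$ is attained only at a spare edge $e$. With probability at least $1-\theta$ the edge $e$ is not offered, and then it is not leading for any cell or line. By \eqref{eq:palm} it remains to show that, given $y$, its marks and the labelling, no other piece of $\omega_y$ has an edge on $c$ with positive probability.

Suppose that another piece does. The path to this piece starts with a node on a crossing $\ell$ of $y$, with anchor $z$. By \eqref{eq:chain}, the set $\pi_\ell(c)$ comes $O(1)$-close to $z$ and to another entry of the frame. In particular, it has diameter at least $W$.

Only finitely many crossings of $y$ satisfy this last condition. Indeed, $\pi_\ell(e)\approx z$, so by \ref{P2} the quasi-geodesic $c$ passes $O(1)$-close to $z$, and hence to a vertex of $y$. By \ref{A2}, applied to the conjugate of $v$ that shifts $c$, there are only finitely many such vertices.

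For each of these crossings, $\pi_\ell(c)$ has diameter at most $0.55N$ by Proposition~\ref{prop:powers}\ref{it:per}. So on one side of $z$ it extends by at most $0.28N$. By \eqref{eq:escape} and independence, with positive probability all these nodes have their other entries on that side, at least $0.3N$ away from $z$. In this case no other piece has an edge on $c$.

\smallskip
\emph{Step 8: Passing to the quotient.}
Let $K=\ncl{w^N}$. By Proposition~\ref{prop:powers}\ref{it:green},
\begin{equation}\label{eq:inj}
\text{vertices with $D(x,x')<0.9N$ and the same image in $P'$ are equal.}
\end{equation}
This applies to the ball of radius $3\rho+2$, to the cells of $P$, to two vertices of a line that are at most half a relator apart, and to the $v$-paths of words that are minimal in $P'$. Hence the new presentation is regular and $P'$ satisfies \ref{A1}.

By \ref{it:small} and \eqref{eq:inj}, the support of $\tilde y$ embeds into $\Gamma'$, so $\tilde y$ defines a function $y'$ on the edges of $\Gamma'$. More generally, since $0.32+0.55<0.9$, we have the following.
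\begin{enumerate}
\item[$(*)$] Let $x$ be a vertex of $\tilde y$ and let $D(x,x')\leq0.55N$. If $x'$ maps to a vertex of $y'$, then $x'$ is a vertex of $\tilde y$.
\end{enumerate}

Consider a cell of $P'$ through an edge of $\supp y'$. It lifts to a cell or a line through the corresponding edge of $\supp\tilde y$. Each of its edges is reached along at most half of the cell. By $(*)$, the edges of $\supp y'$ on the cell correspond exactly to the edges of $\supp\tilde y$ on the lift. Thus $y'$ is a profile, and its leading edges are the images of those of $\tilde y$.

The same argument applies to $v$-paths, by Proposition~\ref{prop:powers}\ref{it:per}. By Proposition~\ref{prop:powers}\ref{it:geod}, it also shows that every geodesic between two vertices of $y'$ lifts to a geodesic between the corresponding vertices of $\tilde y$. In particular, the support is embedded isometrically.

The $K$-translates of $\tilde y$ have disjoint supports. We restrict the distribution of $\tilde y$ to a Borel fundamental domain for $K$ and let $\mu'$ be its image under $\tilde y\mapsto y'$. This measure does not depend on the domain, so it is $P'$-invariant. If $e$ is an edge of $\Gamma$ with image $e'$, then the restriction of $\mu'$ to $\{y'(e')<\infty\}$ is the image of the restriction of $\tilde\mu$ to $\{\tilde y(e)<\infty\}$.

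This gives \ref{C1}, and Step~7 gives \ref{A3}. An edge of $\Gamma'$ has at most one lift $f$ with $D(e,f)\leq0.32N$, so Step~5 gives \ref{C2}. By \ref{it:far} and the isometric embedding, the ball of radius $\rho$ meets the image of at most one piece. By \eqref{eq:palm}, $\mu$ and $\mu'$ thus induce the same measure on functions on this ball that are not identically $\infty$. This proves \ref{it:local}.

It remains to verify \ref{A2}. Let $\gamma'$ be a geodesic between vertices of $y'$, and let $\gamma$ be its lift. By \ref{it:small} and \ref{P2}, any two vertices of $\gamma$ are at $D$-distance at most $0.33N$. Let $g'\in P'$ have infinite order and move $p,p'\in\gamma'$ by at most $M$.

Choose $\delta'$ such that geodesic quadrilaterals in $\Gamma'$ are $\delta'$-slim on vertices, and let $T$ be the square of the number of vertices in a ball of radius $\delta'$. If $\dist(p,p')$ is large, pick $u_1,u_2\in[p,p']$ at distance $TM+2\delta'+1$ from $p$ and $p'$, respectively. Each of the geodesics $(g')^i[p,p']$ with $0\leq i\leq T$ passes within $\delta'$ of both $u_1$ and $u_2$. So two of them share a vertex near $u_1$ and a vertex near $u_2$.

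Translating back and lifting, we find $p_1,p_1',p_2,p_2'\in\gamma$ such that a non-trivial power of $g'$ maps the images of $p_1,p_1'$ to those of $p_2,p_2'$. The quantities $\dist(p_1,p_2)$, $\dist(p_1',p_2')$ and $\dist(p,p')-\dist(p_1,p_1')$ are bounded in terms of $M$ and $P'$.

The element $g=p_2p_1^{-1}$ maps to that power of $g'$, so it has infinite order. The points $gp_1'$ and $p_2'$ have the same image, and both are at $D$-distance at most $0.33N$ from $p_2$. Hence $gp_1'=p_2'$ by \eqref{eq:inj}. Now Step~6 bounds $\dist(p_1,p_1')$, and with it $\dist(p,p')$.
\end{proof}

\section{Treeable simple torsion groups}
Let $0<\varepsilon<1$. We fix a sequence of \emph{tasks} in which every element $g\in F$ occurs once and every pair $(s,g)\in S\times F$ occurs twice. Starting with $(P_0,\mu_0)=(F,\mu_0)$, we construct admissible pairs $(P_j,\mu_j)$, where
\[
P_j=\langle S\mid w_1^{N_1},\dots,w_j^{N_j}\rangle
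\]
and $N_1<N_2<\cdots$ are odd primes. We write $\Gamma_j$ for the Cayley graph and put $Y_j=Y_{\mu_j}$.

Suppose that $(P_{j-1},\mu_{j-1})$ is given. By Proposition~\ref{prop:poisson} and Lemma~\ref{lem:tree}, the conclusions of Lemma~\ref{lem:cyclic} hold for $P_{j-1}$. We choose an element $g_j\in P_{j-1}$ of infinite order as follows.
\begin{enumerate}
\item If the $j$-th task is an element $g$ that has infinite order in $P_{j-1}$, let $g_j=g$.
\item If it is a pair $(s,g)$ with $g\neq1$ in $P_{j-1}$, choose $g_j$ in the coset $s\ncl g$.
\item In all other cases, choose $g_j$ arbitrarily.
\end{enumerate}
The choice in (2) is possible. Indeed, $\ncl g$ is an infinite normal subgroup of a non-elementary hyperbolic group. So the pairs of fixed points $(u^+,u^-)$ of its elements $u$ of infinite order are dense in the square of the boundary. Pick $u$ with $su^+\neq u^-$. Then $su^n$ has infinite order for large $n$.

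The maximal virtually cyclic subgroup containing $g_j$ is cyclic. Let $w_j$ be a shortest word that represents a conjugate of one of its generators. Then $w_j$ is minimal in $P_{j-1}$, and $g_j$ is conjugate to a power of $w_j$.

Next we choose a radius $\rho_j>\rho_{j-1}+1$, where $\rho_0=0$. By Proposition~\ref{prop:poisson} we can take it so large that the following event has probability at least $1-2^{-j}$ for $Y_{j-1}$:
\begin{equation}\label{eq:event}
\begin{gathered}
\text{for each edge $e$ starting at $1$, the set $R(e)$ and all cells}\\
\text{that meet it lie in the ball of radius $\rho_j$.}
\end{gathered}
\end{equation}
Let $\beta_j$ be the number of elements of length at most $\rho_j$ in $F$. We apply Theorem~\ref{thm:key} to $w_j$ and $\rho_j$, with a sufficiently large odd prime $N_j$ that exceeds all previous exponents and satisfies
\begin{equation}\label{eq:exponent}
N_j>\max\{2^j/\varepsilon,\ 4^j\beta_j\}.
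\end{equation}
This yields $(P_j,\mu_j)$ and completes the induction. We define
\[
G=\langle S\mid w_j^{N_j},\ j\in\N\rangle .
\]

\begin{theorem}\label{thm:main}
The group $G$ is an infinite, simple torsion group. Its Cayley graph with respect to $S$ carries a $G$-invariant random spanning tree. The group $G$ is measure equivalent to $F_2$, and
\[
b_1^{(2)}(G)=d-1-\sum_{j=1}^\infty\frac1{N_j}>d-1-\varepsilon .
\]
\end{theorem}
\begin{proof}
The ball of radius $\rho_j$ in $\Gamma_{j-1}$ is not changed at any later stage. So $G$ is infinite and its presentation is regular. Every $g\in F$ has finite order once its task has been treated, so $G$ is a torsion group.

Let $g\in F$ be non-trivial in $G$ and let $s\in S$. The pair $(s,g)$ is treated at two stages $j\neq j'$. In $G/\ncl g$ the generator $s$ agrees with both $g_j$ and $g_{j'}$. Its order in this quotient divides the distinct primes $N_j$ and $N_{j'}$. Hence $G/\ncl g$ is trivial, and $G$ is simple.

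By Theorem~\ref{thm:key}\ref{it:local}, the functions $Y_i$ with $i\geq j-1$ all have the same distribution on the ball of radius $\rho_j$. These distributions define a $G$-invariant random function $Y$ from the edges of the Cayley graph of $G$ to $(0,\infty)$. Being staggered is a condition on single cells and on pairs of cells, so $Y$ is almost surely staggered.

Let each vertex $x$ send mass $1/N_i$ to the initial vertex of the leading edge of the cell of $x\langle w_i\rangle$. The mass transport principle shows that the expected number of leading edges of type $i$ starting at a given vertex is $1/N_i$. By \eqref{eq:exponent}, the probability that the ball of radius $\rho_j$ contains a leading edge of some type $i\geq j$ is at most
\[
\beta_j\sum_{i\geq j}\frac1{N_i}\leq\sum_{i\geq j}4^{-i}\leq2^{-j}.
\]
The event \eqref{eq:event}, formed with the cells of type less than $j$, depends only on the values in this ball. It therefore has probability at least $1-2^{-j}$ for $Y$ as well. Hence, with probability at least $1-2^{1-j}$, the sets $R(e)$ formed with all cells of $G$ are finite for the edges starting at $1$. Since $j$ is arbitrary and $Y$ is invariant, almost surely all sets $R(e)$ are finite. By Lemma~\ref{lem:tree}, the spare edges form an invariant random spanning tree. Its expected degree is $2(d-\sum_j1/N_j)$.

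We pass to an ergodic component of $Y$, for which the computation of the degree remains valid, and take the product with a Bernoulli shift. This gives a free, ergodic, probability measure preserving action of $G$ with a treeing of cost $d-\sum_j1/N_j$. By Gaboriau's theorems~\cite{Gaboriau00,Gaboriau02}, the cost of a treeing equals the cost of the action, and it equals $1+b_1^{(2)}(G)$. This number lies strictly between $1$ and $\infty$. By Hjorth's theorem~\cite{Hjorth06}, an ergodic treeable equivalence relation with such a cost is stably orbit equivalent to a free action of $F_2$. Thus $G$ is measure equivalent to $F_2$.
\end{proof}

\begin{corollary}\label{cor:properties}
The simple torsion group $G$ is non-amenable, weakly amenable, exact and sofic, and it has the Haagerup property. Every non-amenable subgroup of $G$ is treeable and has positive first $\ell^2$-Betti number.
\end{corollary}
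\begin{proof}
Amenability, weak amenability and the Haagerup property are invariants of measure equivalence~\cite{Furman11}. So is membership in Ozawa's class $\mathcal S$, which contains $F_2$ and consists of exact groups~\cite{Sako09}. Treeable equivalence relations are sofic~\cite{EL10}, so $G$ is sofic. Treeability passes to subgroups~\cite{Gaboriau00}, and non-amenable treeable groups have positive first $\ell^2$-Betti number~\cite{Gaboriau02}.
\end{proof}

\begin{remark}
(a) There are infinitely many choices for $N_j$ at every stage, and $w_j$ has order $N_j$ in $G$. Conversely, every non-trivial element of $G$ has order $N_j$ for some $j$, by the proof of Lemma~\ref{lem:cyclic}. So we obtain continuum many pairwise non-isomorphic simple torsion groups in the measure equivalence class of $F_2$.

(b) The exponents were taken to be distinct primes only to make $G$ simple. If they are instead large powers of a fixed odd prime $p$, the same proof yields a $d$-generated $p$-group that is measure equivalent to $F_2$.
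\end{remark}

Residually finite examples are usually obtained by passing to a suitable quotient of a limit group, as in~\cite{LO11}. Our tree need not survive such a step, and we have to leave the following open.

\begin{problem}\label{prob:rf}
Is there a residually finite torsion group that is measure equivalent to $F_2$? Are any of the hereditarily just-infinite groups of~\cite{KS24} treeable?
\end{problem}

\begin{thebibliography}{99}
\bibitem{AGHR02} N. Alon, J. Grytczuk, M. Ha{\l}uszczak and O. Riordan, \emph{Nonrepetitive colorings of graphs}, Random Structures Algorithms \textbf{21} (2002).
\bibitem{Bernshteyn19} A. Bernshteyn, \emph{Measurable versions of the Lov\'asz Local Lemma}, Adv. Math. \textbf{353} (2019).
\bibitem{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES \textbf{122} (2015).
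\bibitem{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BTW07} M. Bridson, M. Tweedale and H. Wilton, \emph{Limit groups, positive-genus towers and measure-equivalence}, Ergodic Theory Dynam. Systems \textbf{27} (2007).
\bibitem{BR77} B. Brown and S. Resnick, \emph{Extreme values of independent stochastic processes}, J. Appl. Probab. \textbf{14} (1977).
\bibitem{CGMT} C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.
\bibitem{Coulon14} R. Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014).
\bibitem{Delzant96} T. Delzant, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J. \textbf{83} (1996).
\bibitem{DS26} M. Donoso-Echenique and E. Silva, \emph{Free Burnside groups of large odd exponent have cost 1}, arXiv:2608.20472.
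\bibitem{EL10} G. Elek and G. Lippner, \emph{Sofic equivalence relations}, J. Funct. Anal. \textbf{258} (2010).
\bibitem{FK23} C. Feldkamp and S. Kionke, \emph{On upper bounds for the first $\ell^2$-Betti number}, Proc. Amer. Math. Soc. \textbf{151} (2023).
\bibitem{Furman11} A. Furman, \emph{A survey of measured group theory}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.
\bibitem{Gaboriau00} D. Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. \textbf{139} (2000).
\bibitem{Gaboriau02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES \textbf{95} (2002).
\bibitem{Gaboriau05} D. Gaboriau, \emph{Examples of groups that are measure equivalent to the free group}, Ergodic Theory Dynam. Systems \textbf{25} (2005).
\bibitem{GL09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009).
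\bibitem{Hjorth06} G. Hjorth, \emph{A lemma for cost attained}, Ann. Pure Appl. Logic \textbf{143} (2006).
\bibitem{KS24} S. Kionke and E. Schesler, \emph{Hereditarily just-infinite torsion groups with positive first $\ell^2$-Betti number}, arXiv preprint, January 2024.
\bibitem{Kun13} G. Kun, \emph{Expanders have a spanning Lipschitz subgraph with large girth}, arXiv:1303.4982.
\bibitem{LO11} W. L\"uck and D. Osin, \emph{Approximating the first $L^2$-Betti number of residually finite groups}, J. Topol. Anal. \textbf{3} (2011).
\bibitem{LS77} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.
\bibitem{LPS06} R. Lyons, Y. Peres and O. Schramm, \emph{Minimal spanning forests}, Ann. Probab. \textbf{34} (2006).
\bibitem{MT10} R. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM \textbf{57} (2010).
\bibitem{Olshanskii93} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993).
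\bibitem{OT13} D. Osin and A. Thom, \emph{Normal generation and $\ell^2$-Betti numbers of groups}, Math. Ann. \textbf{355} (2013).
\bibitem{Sako09} H. Sako, \emph{The class $\mathcal S$ as an ME invariant}, Int. Math. Res. Not. (2009).
\end{thebibliography}

\end{document}
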